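\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{exa}[pro]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bou}{\mathbf{B}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\mba}{\overline{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\title[Harmonic functions at singular points]{Continuity of harmonic functions at singular points of subanalytic and complex analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

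\begin{document}

\begin{abstract}
We prove that bounded harmonic functions on the regular locus of a complex analytic set, endowed with a Hermitian metric, extend continuously across the singularities exactly when the set is locally irreducible. The modulus of continuity at a singular point $x_0$ is at worst a negative power of $|\log|x-x_0||$, and this behavior does occur on the surface $xy=z^3$. We derive this from a theorem on the Neumann problem on subanalytic manifolds that satisfy the Euclidean Sobolev inequality. Solutions are H\"older continuous, only logarithmically continuous, or possibly discontinuous at a point of the frontier, according as the largest codimension of the tangent cone of a separating set is one, two, or more than two.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{VV}, A.~Valette and G.~Valette showed that if $M$ is a bounded subanalytic manifold and $p$ is large, then the functions of $W^{1,p}(M)$ have traces on all the strata of the frontier, with one value for each local connected component of $M$. The natural exponent for the Laplace equation is however $p=2$, and a function of $W^{1,2}(M)$ has in general no value at a singular point. This article is devoted to the question of whether the \emph{solutions} of the equation nevertheless have one.

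The main example is the regular locus of a complex analytic set, with the metric induced by the ambient space. Solutions of finite energy are then bounded, thanks to the Sobolev inequality of Michael and Simon \cite{MS}, and Li and Tian \cite{LT} bounded the heat kernel of projective varieties. H\"older continuity is known in settings where small balls satisfy a scale invariant Poincar\'e inequality, such as Lipschitz domains \cite{Ni}, Riemannian polyhedra \cite{EF}, iterated edge spaces \cite{ACM}, and area minimizing hypersurfaces \cite{BG}. This inequality already fails on the surface $xy=z^3$, and as far as we know the continuity of harmonic functions was open even for normal surfaces. The later work on subanalytic manifolds \cite{V2,V3} provides weak solutions and embedding theorems, but does not decide this question.

We show that a bounded function with bounded Laplacian has a limit at every singular point along each local irreducible component, and reaches it at least at a logarithmic rate (Theorem \ref{thm_complex}). In particular, the eigenfunctions and the heat kernel of a normal projective variety are continuous (Corollary \ref{cor_heat}). The logarithm cannot be removed, for $xy=z^3$ carries a harmonic function which is not H\"older continuous (Example \ref{exa_A2}).

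These facts come from a real statement (Theorem \ref{thm_main}), valid on any subanalytic manifold that satisfies the Euclidean Sobolev inequality near the considered point. We look at the subanalytic sets that cut the germ into at least two parts of positive density, and denote by $s(M)$ the largest codimension of their tangent cones. If $s(M)=1$, the solutions of the Neumann problem are H\"older continuous at this point. If $s(M)=2$, they are continuous and the optimal modulus is logarithmic. If $s(M)\ge3$, some solution has no limit. We then prove that $s(M)\le2$ for irreducible complex germs (Proposition \ref{pro_lefschetz}).

The method is that of \cite{VV}. It rests on G.~Valette's Lipschitz conic structure theorem, which retracts the germ onto its vertex by mappings $r_s$ that are $Cs$-Lipschitz and whose Jacobian is at least a power of $s$, and on the bi-Lipschitz triviality of stratifications. In \cite{VV} the polynomial loss due to the Jacobian is absorbed by taking $p$ large. Here we use triviality to pass to two-dimensional slices, on which this loss only appears under a logarithm (Lemma \ref{lem_local}). Integration along the same retraction also yields a monotonicity formula (Lemma \ref{lem_mono}), and we conclude because $\int_0\frac{dt}{t|\log t|}$ diverges.

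Separating sets were introduced by Birbrair, Fernandes, and Neumann \cite{BFN} as obstructions to metric conicalness. Our monotonicity formula is modeled on the one for minimal submanifolds \cite{MS}, and the truncation argument of Lemma \ref{lem_local} goes back to Maz'ya \cite{Ma}. Eigenvalues of order $1/|\log t|$, which are behind the case $s(M)=2$, were obtained by Dai and Yoshikawa \cite{DY} for degenerating compact curves.

\subsection{Some notations}
In the whole article, $M\subset\R^n$ is a bounded subanalytic $C^\infty$ submanifold of dimension $m\ge2$, with $0\in\mba\setminus M$. We write $\bou(x,\rho)$ and $\sph(x,\rho)$ for open balls and spheres, $\sph$ for the unit sphere, and $M^\rho:=M\cap\bou(0,\rho)$. Radii are always assumed to be small. The volume of a subset $E$ of a given manifold is $|E|$. We write $\lesssim$ for an inequality up to a constant that is independent of the radii. The letter $a$ stands for a positive exponent which may decrease from one line to the next. For a function $v$ on $M^\rho$ we set
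$$\|v\|_\rho^2:=\rho^{-m}\int_{M^\rho}v^2,\qquad E_v(\rho):=\rho^{2-m}\int_{M^\rho}|\nabla v|^2 .$$

The tangent cone $C(Y)$ of a set $Y$ is the set of limits of sequences $y_i/t_i$, with $y_i\in Y$ and $t_i\to0^+$. If $Z\subset\sph$ is closed, we put $d_Z(x):=\dist(x/|x|,Z)$, which is $+\infty$ if $Z$ is empty.

We fix a measurable field $A$ of symmetric endomorphisms of $TM$ such that $|A(x)-Id|\lesssim|x|^a$. Given $f\in L^\infty(M)$, we call $u\in W^{1,2}(M^R)$ a {\bf solution on $M^R$} if
\begin{equation}\label{eq_weak}
\int_{M^R}\langle A\nabla u,\nabla\varphi\rangle=\int_{M^R}f\varphi
\end{equation}
for all $\varphi\in W^{1,2}(M)$ that vanish outside $M^R$. This is the equation $-\operatorname{div}(A\nabla u)=f$ with Neumann condition on the frontier of $M$. After a linear change of coordinates, it includes the Laplace operator of the metric induced by any smooth Riemannian metric of $\R^n$.

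\section{Subanalytic sets}

Globally subanalytic sets and mappings will be called {\bf definable}. We shall use the following standard facts (see \cite{BM,vdD,YC}).
\begin{enumerate}[(S1)]
\item We have $|M\cap\bou(x,\rho)|\lesssim\rho^m$, uniformly in $x$. A bounded definable set of dimension $k$ can be covered by $O(\delta^{-k})$ balls of radius $\delta$.
\item A bounded definable function of $t>0$ has a limit at $0$, and is $O(t^a)$ if this limit is zero (\L ojasiewicz's inequality). The same is true of $t\mapsto\int_Ne(t,\theta)\,d\theta$, if $e$ is bounded and definable and $N$ is a bounded definable manifold. Indeed, by \cite{CLR}, this integral is a polynomial in $\log t$ with definable coefficients.
\item In a definable family of sets, the number of connected components is bounded, and the relation ``lying in the same component'' is definable.
\item The germ at $0$ of a subanalytic set $S\not\ni0$ has finitely many connected components, which we call {\bf the components of $S$}. Each of them meets the small spheres and annuli centered at $0$ in connected sets. If $U\subset M$ is subanalytic, its {\bf density} $\lim_{\rho\to0}\rho^{-m}|U\cap M^\rho|$ exists \cite{KR}, and it vanishes if $\dim C(U)<m$.
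\end{enumerate}

The tool we borrow from \cite{VV} is the following theorem of \cite{V1}.

\begin{thm}[Lipschitz conic structure]\label{thm_conic}
Let $X\subset\R^n$ be a subanalytic set containing $0$. For $\ep>0$ small, there is a Lipschitz subanalytic homeomorphism $H$ from the cone over $X\cap\sph(0,\ep)$ with vertex $0$ onto $X\cap\overline{\bou}(0,\ep)$, which preserves the norm, is the identity on $X\cap\sph(0,\ep)$, and has a Lipschitz inverse outside every ball centered at $0$. Moreover, there is $C$ such that, for each $s\in(0,1]$, the mapping $r_s(x):=H(sH^{-1}(x))$ is $Cs$-Lipschitz and has a Lipschitz inverse.
\end{thm}

If $X=W\cup\{0\}$, with $W$ open in $M$, there is therefore $\nu$ such that almost everywhere
\begin{equation}\label{eq_jac}
s^\nu\lesssim\jac r_s\lesssim s^m .
\end{equation}
The lower bound is the key estimate of \cite{VV}. It follows for instance from $r_{st}=r_s\circ r_t$ and the fact that $r_{1/2}^{-1}$ is Lipschitz.

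\subsection{Stratifications}
We need bi-Lipschitz trivializations whose constants are controlled near the origin. They are provided by Mostowski's Lipschitz stratifications \cite{Mo}, whose existence for subanalytic sets is due to Parusi\'nski \cite{Pa1,Pa2}.

\begin{thm}\label{thm_strat}
There are closed subanalytic sets $X^0\subset\dots\subset X^m=\mba$ and a constant $C$ with the following properties. Each $X^j\setminus X^{j-1}$ is empty or a manifold of dimension $j$, and both $M$ and $\{0\}$ are unions of connected components of these manifolds (the strata). If $K$ is compact, with $X^{j-1}\subset K\subset X^j$, every vector field on $K$ which is tangent to the strata, $L$-Lipschitz, and bounded by $L'$, extends to a $C(L+L')$-Lipschitz vector field on $\mba$ tangent to the strata.
\end{thm}

We fix such a stratification once and for all.

\begin{lem}\label{lem_product}
Given $1\le l<m$ and $\delta>0$, there is a constant $C$ for which the following holds. Let $x\in M$ satisfy $\dist(x,X^{l-1})\ge\delta|x|$, and set $\ell:=|x|/C$. There are a submanifold $F\subset M\cap\bou(x,\ell)$ of dimension $m-l$ containing $x$, and a $C$-bi-Lipschitz homeomorphism $\Lambda$ from $F\times(-\ell,\ell)^l$ onto an open subset of $M^{2|x|}$ containing $M\cap\bou(x,\ell/C)$, with $\Lambda(x,0)=x$. For $\ell'<\ell$, the image of $(F\cap\overline{\bou}(x,\ell'))\times[-\ell',\ell']^l$ is closed in $M$.
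\end{lem}

\begin{proof}
Let $\theta>0$ be a small constant and $d_j:=\dist(x,X^j)$. As $d_m=0$, there is a smallest $j\ge l$ such that $d_j\le\theta d_{j-1}$, and then $d_{j-1}\ge\theta^m\delta|x|$. Take $z\in X^j$ with $|x-z|=d_j$, so that $d:=\dist(z,X^{j-1})\ge d_{j-1}/2$. Choose orthonormal vectors $e_1,\dots,e_l$ tangent to $X^j$ at $z$.

The field equal to $0$ on $X^{j-1}$ and to $d\,e_i$ at $z$ is $1$-Lipschitz. Extending it by Theorem \ref{thm_strat} and dividing by $d$, we get a field $v_i$ tangent to the strata, with Lipschitz constant $O(1/d)$, such that $|v_i-e_i|\lesssim\theta$ on $\bou(x,\theta d_{j-1})$. Let $\pi$ be the orthogonal projection onto the span of the $e_i$. If $\theta$ is small, we may replace the $v_i$ on this ball with linear combinations, having bounded and $O(1/d)$-Lipschitz coefficients, so as to have $\pi(v_i)=e_i$.

In particular, $\pi_{|M}$ is a submersion there, and $F:=\{p\in M\cap\bou(x,\ell):\pi(p)=\pi(x)\}$ is a manifold. The local flows $\phi^i$ of the $v_i$ preserve the strata. We set $\Lambda(p,y):=\phi^l_{y_l}\circ\dots\circ\phi^1_{y_1}(p)$. The inverse is obtained by reading $y$ from $\pi$ and running the flows backwards. Both mappings are uniformly Lipschitz by Gr\"onwall's inequality. The last assertion holds because $\Lambda$ extends to the closure of $F$ and preserves the strata.
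\end{proof}

\section{Manifolds with the Sobolev property}

\begin{dfn}
We say that $M$ has the {\bf Sobolev property} (at $0$) if there are $C$ and $R_0>0$ such that
\begin{equation}\label{eq_sob}
\|\varphi\|_{L^{m/(m-1)}(M)}\le C\|\nabla\varphi\|_{L^1(M)}
\end{equation}
for all $\varphi\in W^{1,1}(M)$ that vanish outside $M^{R_0}$.
\end{dfn}

This holds for open sets with the cone property \cite{Ma}, and for complex analytic sets (section \ref{sect_complex}). \emph{We assume it throughout this section.} The continuity theorem will be stated in section \ref{sect_modulus}, after the necessary local estimates.

\subsection{Some key facts}
We first list three classical consequences of (\ref{eq_sob}) and (S1).
\begin{enumerate}[(1)]
\item Moser's iteration (as in \cite[Theorem 8.17]{GT}) shows that a solution on $M^R$ satisfies, for $\rho\le R$ and $\lambda\in\R$,
\begin{equation}\label{eq_moser}
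\sup_{M^{\rho/2}}|u-\lambda|\lesssim\|u-\lambda\|_\rho+\rho^2\|f\|_\infty .
\end{equation}
\item Applying (\ref{eq_sob}) to truncations of the inner distance, one finds that every ball of radius $\ell$ for the inner metric of $M$, contained in $M^{R_0}$, has volume $\gtrsim\ell^m$.
\item Applying (\ref{eq_sob}) to $\varphi^2$, we get $\|\varphi\|_R^2\lesssim E_\varphi(R)$ if $\varphi$ vanishes outside $M^R$. By the Lax--Milgram theorem, for each $\psi\in W^{1,2}(M^R)$ there is thus a solution $u$ on $M^R$, with $f=0$, such that
\begin{equation}\label{eq_dirichlet}
\|u-\psi\|_R^2\lesssim E_\psi(R).
\end{equation}
\end{enumerate}

The next two lemmas are our two applications of Theorem \ref{thm_conic}. The first one says that, in the mean, $M$ can be dilated like a cone.

\begin{lem}\label{lem_dilation}
There are a bounded function $\mu\ge0$ and a tangent vector field $V$, defined almost everywhere on $M^\ep$, such that
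\begin{equation}\label{eq_muV}
\int_{M^\rho}|\mu-1|\lesssim\rho^{m+a},\qquad\int_{M^\rho}|\mu V-x|^2\lesssim\rho^{m+2+a},
\end{equation}
and such that, for $v\in W^{1,2}(M^R)$, the function $\rho\mapsto\rho^{-m}\int_{M^\rho}v\mu$ is locally absolutely continuous on $(0,R]$, with
\begin{equation}\label{eq_dilation}
\rho\frac{d}{d\rho}\Big(\rho^{-m}\int_{M^\rho}v\mu\Big)=\rho^{-m}\int_{M^\rho}\langle\nabla v,V\rangle\mu .
\end{equation}
\end{lem}

\begin{proof}
Apply Theorem \ref{thm_conic} to $M\cup\{0\}$, with $\ep$ so small that $N:=M\cap\sph(0,\ep)$ is a manifold. The mapping $P(t,\theta):=r_{t/\ep}(\theta)$ is a definable, locally bi-Lipschitz parametrization of $M^\ep$ by $(0,\ep)\times N$, with $|P|=t$. Write its Jacobian as $t^{m-1}j(t,\theta)$. Since $H$ is Lipschitz, $j$ and $\partial_tP$ are bounded.

By (S2), for almost every $\theta$, the function $j(t,\theta)$ has a limit $j_0(\theta)$ as $t\to0$. Likewise $\partial_tP$ has a limit, which must also be the limit of $P/t$. Dominated convergence and (S2) then give
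\begin{equation}\label{eq_rate}
\int_N\big(|j-j_0|+|\partial_tP-P/t|\big)\,d\theta\lesssim t^a .
\end{equation}
As $r_s(P(t,\theta))=P(st,\theta)$, we have $\jac r_s=s^mj(st,\theta)/j(t,\theta)$ at $P(t,\theta)$. The upper bound in (\ref{eq_jac}) thus yields $j_0\lesssim j$.

Set $\mu:=j_0/j$ and $V:=t\,\partial_tP$. Then $\mu$ is bounded and $|V|\lesssim|x|$, so that (\ref{eq_muV}) follows from (\ref{eq_rate}). Finally,
$$\rho^{-m}\int_{M^\rho}v\mu=\int_0^1\int_Nv(P(s\rho,\theta))\,j_0(\theta)\,s^{m-1}d\theta\,ds,$$
and (\ref{eq_dilation}) is obtained by differentiating under the integral sign.
\end{proof}

The second lemma says that the necks of a connected germ are at worst polynomially thin.

\begin{lem}\label{lem_neck}
Let $W$ be an open subanalytic subset of $M$ with connected germ at $0$, let $\kappa\in(0,1)$, and set $W_\rho:=\{x\in W:(1-\kappa)\rho<|x|<\rho\}$. There is $\nu$ such that, for every $\sigma>0$, if $g\in W^{1,1}(W_\rho)$ and the sets $\{g=0\}$ and $\{g=1\}$ both have volume at least $\sigma\rho^m$, then
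$$\int_{W_\rho}|\nabla g|\ge c_\sigma\rho^\nu,$$
where $c_\sigma>0$ is independent of $g$ and $\rho$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm_conic} to $W\cup\{0\}$ and put $s:=\rho/\ep$, so that $r_s(W_\ep)=W_\rho$. By the upper bound in (\ref{eq_jac}), the function $g\circ r_s$ takes each of the values $0$ and $1$ on a subset of $W_\ep$ of volume at least some $\sigma'>0$, which is independent of $\rho$. As $W_\ep$ is connected and has finite volume, it contains a relatively compact connected smooth domain whose complement has volume less than $\sigma'/2$. Poincar\'e's inequality on this fixed domain bounds $\int_{W_\ep}|\nabla(g\circ r_s)|$ from below. By the lower bound in (\ref{eq_jac}), this integral is $\lesssim s^{1-\nu}\int_{W_\rho}|\nabla g|$.
\end{proof}

\subsection{Separating sets}

\begin{dfn}\label{dfn_sep}
Let $Y$ be a subanalytic subset of $M$ which is closed in $M$. We set $\codim Y:=m-\dim C(Y)$ if $0\in\overline Y$, and $\codim Y:=\infty$ otherwise. We say that $Y$ is a {\bf separating set} if $M\setminus Y$ has at least two components of positive density. We denote by $s(M)$ the largest codimension of a separating set, with $s(M):=1$ if none has codimension at least $2$.
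\end{dfn}

A finite codimension is at most $m-1$, so that $s(M)=2$ requires $m\ge3$. The separating sets of codimension at least $2$ are the subanalytic version of those of \cite{BFN}.

If $Z\subset\sph$ is compact and subanalytic, and the cone over $Z$ has dimension at most $m-s$, then (S1) gives
\begin{equation}\label{eq_tube}
|\{x\in M^\rho:d_Z(x)\le\delta\}|\lesssim\delta^s\rho^m .
\end{equation}

\begin{lem}\label{lem_cutoff}
If $\codim Y\ge2$ and $U$ is a component of $M\setminus Y$, there is a function $\psi_U$ of class $W^{1,2}$ near the origin, with $0\le\psi_U\le1$, such that
\begin{equation}\label{eq_cutoff}
\rho^{-m}\int_{M^\rho}|\psi_U-\one_U|+\rho^{1-m}\int_{M^\rho}|\nabla\psi_U|\lesssim\rho^a,\qquad E_{\psi_U}(\rho)\lesssim\frac1{|\log\rho|}.
\end{equation}
If $\codim Y\ge3$, we have in addition $E_{\psi_U}(\rho)\lesssim\rho^a$.
\end{lem}

\begin{proof}
If $0\notin\overline Y$, take $\psi_U:=\one_U$. Otherwise $m\ge3$. Let $Z:=C(Y)\cap\sph$ and $s:=\codim Y$. By (S2), there is $b>0$ such that $d_Z(x)\le|x|^{3b}$ on $Y$ near $0$. Take a Lipschitz function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,b]$ and to $0$ on $[2b,\infty)$, and set
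$$\psi_U(x):=\one_U(x)\,\chi\Big(\frac{\log d_Z(x)}{\log|x|}\Big).$$
This function vanishes near $Y$, so it is locally Lipschitz on $M$. It coincides with $\one_U$ where $d_Z\ge|x|^b$. Its gradient is supported in $\{|x|^{2b}\le d_Z\le|x|^b\}$ and is $\lesssim(|x|\,d_Z\,|\log|x||)^{-1}$.

Cut $M^\rho\setminus M^{\rho/2}$ into the sets where $d_Z$ is comparable to a dyadic number $\delta$. There are $O(|\log\rho|)$ relevant values of $\delta$, and all of them are $\lesssim\rho^b$. By (\ref{eq_tube}), the integrals of $|\nabla\psi_U|$ and $|\nabla\psi_U|^2$ over this annulus are respectively bounded by multiples of
$$\rho^{m-1}\sum_\delta\delta^{s-1}\qquad\mbox{and}\qquad\rho^{m-2}|\log\rho|^{-2}\sum_\delta\delta^{s-2}.$$
It remains to sum over the dyadic annuli, using $m\ge3$.
\end{proof}

We can now state the monotonicity formula. We fix finitely many functions $\psi_1,\dots,\psi_q$ (possibly none) provided by Lemma \ref{lem_cutoff}.

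\begin{lem}\label{lem_mono}
There are positive constants $c$ and $C$ with the following property. Let $u$ be a solution on $M^{2R}$ and let $\psi=\lambda_0+\sum_{i\ge1}\lambda_i\psi_i$, with $\lambda_i\in\R$. Let $\omega$ be an upper bound for $\sup_{M^{2R}}|u-\lambda_0|$, for $R\|f\|_\infty$, and for $|\lambda_i|$, $i\ge1$. Then, for $\rho<R$,
\begin{equation}\label{eq_mono}
\|u-\psi\|_\rho^2+c\int_\rho^RE_u(t/2)\frac{dt}t\le\|u-\psi\|_R^2+C\int_\rho^RE_\psi(t)\frac{dt}t+CR^a\omega^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $w:=u-\psi$, so that $|w|\lesssim\omega$. Caccioppoli's inequality and (\ref{eq_cutoff}) give $E_w(t)\lesssim\omega^2$ for $t\le R$. Set
$$G(t):=t^{-m}\int_{M^t}w^2\mu,\qquad\Phi(x):=\tfrac12(t^2-|x|^2)_+ .$$
On $M^t$, the gradient of $\Phi$ is the tangential part of $-x$. By Lemma \ref{lem_dilation}, the Cauchy--Schwarz inequality, and our assumption on $A$,
$$tG'(t)=2t^{-m}\int_{M^t}w\langle\nabla w,\mu V\rangle=-2t^{-m}\int_{M^t}w\langle A\nabla w,\nabla\Phi\rangle+O(t^a\omega^2).$$
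Testing (\ref{eq_weak}) with $w\Phi$, we obtain
$$-\int w\langle A\nabla w,\nabla\Phi\rangle=\int\Phi\langle A\nabla u,\nabla w\rangle+\int w\langle A\nabla\psi,\nabla\Phi\rangle-\int fw\Phi .$$
The last two integrals are $O(t^{m+a}\omega^2)$, by (\ref{eq_cutoff}) and the bound on $f$. The first one is at least $c\int\Phi|\nabla u|^2-C\int\Phi|\nabla\psi|^2$. Since $\Phi\le t^2$ everywhere and $\Phi\ge t^2/4$ on $M^{t/2}$, this gives
$$tG'(t)\ge cE_u(t/2)-CE_\psi(t)-Ct^a\omega^2 .$$
We integrate this inequality, and use that $G(t)=\|w\|_t^2+O(t^a\omega^2)$ by (\ref{eq_muV}).
\end{proof}

\subsection{Functions of small energy}
In this subsection we fix $k\in\{1,2\}$, with $k<m$, and we set
$$l:=m-k,\qquad Z:=C(X^{l-1})\cap\sph .$$
We consider radii $\rho$ and functions $v\in W^{1,2}(M^{2\rho})$ with $|v|\le1$. A quantity depending on $\rho$ and $v$ will be said to be {\bf negligible} if it tends to zero, uniformly, as
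$$\rho+|\log\rho|^{k-1}E_v(2\rho)\to0 .$$
The following lemma is the main step of the article.

\begin{lem}\label{lem_local}
For every $\xi\in\sph\setminus Z$ there is $\kappa\in(0,1)$ such that, if $W$ is a component of $\{x\in M:|x/|x|-\xi|<\kappa\}$ and $W_\rho$ is as in Lemma \ref{lem_neck}, then $\inf_{\lambda\in\R}\rho^{-m}\int_{W_\rho}|v-\lambda|$ is negligible.
\end{lem}

\begin{proof}
As $\xi\notin Z$, there is $\delta>0$ such that $\dist(x,X^{l-1})\ge\delta|x|$ when $|x|$ is small and $x/|x|$ is close to $\xi$. Apply Lemma \ref{lem_product} at a point $x\in W_\rho$, and let $F':=F\cap\bou(x,\ell/2)$. The diameter of $W_\rho$ is $O(\kappa\rho)$, so for $\kappa$ small we have $W_\rho\subset\Lambda(F'\times(-\ell,\ell)^l)$.

We now dilate everything by $1/\rho$, keeping the same names, and write $E:=E_v(2\rho)$ and $T:=|\log\rho|$. Then $\ell$ is comparable to $1$, the inequality (\ref{eq_sob}) is unchanged, and $|F|\lesssim1$ by (S1). Let $\bar v(p)$ be the mean of $v(\Lambda(p,\cdot))$ over the cube, and define $g$ on $W_\rho$ by $g(\Lambda(p,y)):=\bar v(p)$. By Poincar\'e's inequality on the cube and Jensen's inequality,
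$$\int_{W_\rho}|v-g|^2\lesssim E,\qquad\int_F|\nabla\bar v|^2\lesssim E .$$
It thus suffices to prove the lemma with $g$ instead of $v$.

If $k=1$, the connected set $W_\rho$ projects into a single component of the curve $F$, on which the oscillation of $\bar v$ is $\lesssim\sqrt E$. This settles that case.

Assume now that $k=2$, so that $F$ is a surface and $m\ge3$.

\medskip
\noindent{\bf Step 1.} We claim that if $\varphi\in W^{1,2}(F)$ vanishes outside $\bou(x,3\ell/4)$ and takes values in $[0,1]$, and if $\mathcal A>0$ is small enough, then
\begin{equation}\label{eq_iso}
|\{\varphi>0\}|\le2\mathcal A\ \mbox{ and }\ |\{\varphi=1\}|\ge\mathcal A\quad\Longrightarrow\quad\int_F|\nabla\varphi|\gtrsim\sqrt{\mathcal A}.
\end{equation}
Let $K$ be a large constant. Take a cut-off function $\zeta(y)$ equal to $1$ for $|y|\le K\sqrt{\mathcal A}$ and to $0$ for $|y|\ge2K\sqrt{\mathcal A}$, with $|\nabla\zeta|\le(K\sqrt{\mathcal A})^{-1}$. If $\mathcal A$ is small, the function $\varphi(p)\zeta(y)$, transported by $\Lambda$ and extended by $0$, belongs to $W^{1,1}(M)$. Applying (\ref{eq_sob}) to it and dividing by $\mathcal A^{(m-1)/2}$, we get
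$$K^{m-3+\frac2m}\lesssim K^{m-2}\mathcal A^{-1/2}\int_F|\nabla\varphi|+K^{m-3}.$$
For $K$ large, the last term is absorbed by the left-hand side, which proves (\ref{eq_iso}).

\medskip
\noindent{\bf Step 2.} Suppose that the lemma fails. Considering a median of $g$, we find $\sigma>0$ and a sequence of pairs $(\rho,v)$, with $\rho\to0$ and $TE\to0$, for each of which there is $\lambda$ such that $\{g\le\lambda\}$ and $\{g\ge\lambda+\sigma\}$ both have volume at least $\sigma$.

Let $L$ be a large integer, and divide $(\lambda,\lambda+\sigma)$ into $L$ open intervals of equal length. One of them, say $I$, satisfies $|\{\bar v\in I\}|\lesssim1/L$. Denote its middle third by $I'$. Let $\tau$ be the continuous function which is $0$ below $I'$, $1$ above $I'$, and affine on $I'$. By Lemma \ref{lem_neck} (in which we may increase $\nu$) and the Cauchy--Schwarz inequality,
$$c_\sigma\rho^\nu\le\int_{W_\rho}|\nabla(\tau\circ g)|\lesssim\frac L\sigma\,\sqrt E\;|F'\cap\{\bar v\in I'\}|^{1/2}.$$
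As $E$ tends to zero, we therefore have, far enough in the sequence,
\begin{equation}\label{eq_band}
|F'\cap\{\bar v\in I'\}|\ge\rho^{2\nu}.
\end{equation}

\medskip
\noindent{\bf Step 3.} Let $\tau':\R\to[0,1]$ be a $(3L/\sigma)$-Lipschitz function, equal to $1$ on $I'$ and to $0$ outside $I$. For $p\in F$, set
$$h(p):=\Big(\tau'(\bar v(p))-\big(\tfrac4\ell|p-x|-2\big)_+\Big)_+ .$$
This function takes values in $[0,1]$, vanishes outside $\bou(x,3\ell/4)$, and satisfies $|\nabla h|\lesssim\frac L\sigma|\nabla\bar v|+1$. Moreover, $\mathcal A_0:=|\{h>0\}|\lesssim1/L$, and $|\{h=1\}|\ge\rho^{2\nu}$ by (\ref{eq_band}). Define
$$s_i:=\inf\{s\ge0:|\{h>s\}|\le2^{-i}\mathcal A_0\},\qquad F_i:=\{s_i<h<s_{i+1}\}.$$
Then $s_0=0$, and $s_{i_0}=1$ for some $i_0\lesssim T$.

If $s_i<s_{i+1}$, we apply (\ref{eq_iso}), with $\mathcal A=2^{-i-1}\mathcal A_0$, to $\varphi:=\min\big(1,(h-s_i)_+/(s_{i+1}-s_i)\big)$. This is possible if $L$ is large. As $|F_i|\le2\mathcal A$, we obtain
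$$s_{i+1}-s_i\lesssim\mathcal A^{-1/2}\int_{F_i}|\nabla h|\lesssim\frac L\sigma\|\nabla\bar v\|_{L^2(F_i)}+(2^{-i}\mathcal A_0)^{1/2}.$$
The sets $F_i$ are disjoint, so summing over $i<i_0$ gives
$$1\lesssim\frac L\sigma\sqrt{TE}+\frac1{\sqrt L},$$
with a constant independent of $L$. Choosing $L$ large and then letting $TE$ tend to zero, we reach a contradiction.
\end{proof}

We now assemble these local estimates.

\begin{pro}\label{pro_branches}
There is a set $Y$ with $\codim Y\ge k+1$ such that, if $U_1,\dots,U_N$ are the components of $M\setminus Y$ of positive density, then
$$\inf_{\lambda\in[-1,1]^N}\Big\|v-\sum_{i=1}^N\lambda_i\one_{U_i}\Big\|_\rho$$
is negligible. If $s(M)\le k$, then $N=1$.
\end{pro}

\begin{proof}
For $\delta>0$ and for $b>0$ rational, let
$$M(\delta):=\{x\in M:d_Z(x)>\delta\},\qquad Y_b:=\{x\in M:d_Z(x)\le|x|^b\}.$$
The cone $C(Y_b)$ lies in the cone over $Z$, so that $\codim Y_b\ge k+1$ and $Y_b$ has density zero. Let $N(b)$ be the number of components of $M\setminus Y_b$ of positive density. By (\ref{eq_tube}), each of them contains a component of $M(\delta)$ of positive density if $\delta$ is small. Hence $N(b)$ is bounded, by (S3). We choose $b$ such that $N:=N(b)$ is maximal, and set $Y:=Y_b$. The last assertion then follows from the definition of $s(M)$.

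Fix $\delta>0$ small. We claim that there is $\delta'\in(0,\delta)$ such that any two components of $M(\delta)$ of positive density that lie in the same $U_i$ also lie in the same component of $M(\delta')$. Take definable arcs $\gamma_1$ and $\gamma_2$ in two such components, with $|\gamma_1(t)|=|\gamma_2(t)|=t$. Let $\delta(t)$ be the supremum of the $\delta'\le\delta$ such that $\gamma_1(t)$ and $\gamma_2(t)$ can be joined in $M(\delta')\cap\sph(0,t)$. This function is definable by (S3). If it tended to $0$, we would have $\delta(t)<t^{b'}$ for some rational $b'\in(0,b)$. By (S4), the two arcs would then lie in distinct components of $M\setminus Y_{b'}$, both of positive density. As every other $U_j$ also contains such a component, we would get $N(b')>N$, which is impossible. The claim follows.

Cover the compact set $\{\xi\in\sph:d_Z(\xi)\ge\delta'\}$ with finitely many caps $\{|\cdot-\,\xi|<\kappa/2\}$, where $\kappa=\kappa(\xi)$ is given by Lemma \ref{lem_local}. For each component $W$ as in this lemma, let $W'$ be the part of $W$ lying over the smaller cap, and discard $W$ if the germ of $W'$ is empty. The germs $W'$ are open and cover $M(\delta')$. Any two of them that meet a given component of $M(\delta')$ are thus linked by a chain of such germs, in which consecutive terms share a definable arc $\gamma$ tending to $0$. The two corresponding sets $W$ both contain the inner ball of center $\gamma(t)$ and radius $ct$, for some $c>0$, and this ball has volume $\gtrsim t^m$.

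Consequently, the part of a component of $M(\delta')$ where $\delta\rho<|x|<\rho$ is covered by sets $W_{\tau\rho}$, with $\tau$ in a fixed finite subset of $(0,1]$, any two of which are linked by a chain whose consecutive terms overlap in a volume $\gtrsim\rho^m$. By Lemma \ref{lem_local}, $v$ is constant on each of these sets up to a negligible error in the mean. The overlaps force the constants to agree up to a negligible error.

By the claim, there are thus $\lambda_i\in[-1,1]$ such that $\rho^{-m}\int|v-\lambda_i|$ is negligible, the integral being taken over $U_i\cap M(\delta)\cap\{\delta\rho<|x|<\rho\}$. By (\ref{eq_tube}), the remainder of $M^\rho$ has volume at most $(C\delta+o(1))\rho^m$. As $|v|\le1$ and $\delta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The modulus of continuity}\label{sect_modulus}

\begin{thm}\label{thm_main}
Assume that $M$ has the Sobolev property. There are positive numbers $\alpha$ and $\beta$ such that the following holds.
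\begin{enumerate}[(i)]
\item If $s(M)=1$, every solution satisfies $\osc_{M^\rho}u\lesssim\rho^\alpha$.
\item If $s(M)=2$, every solution satisfies $\osc_{M^\rho}u\lesssim|\log\rho|^{-\alpha}$. Moreover, there is a solution on some $M^R$, with $f=0$, such that $\osc_{M^\rho}u\gtrsim|\log\rho|^{-\beta}$.
\item If $s(M)\ge3$, there is a solution on some $M^R$, with $f=0$, that has no limit at the origin.
\end{enumerate}
\end{thm}

\begin{proof}
\noindent{\bf Proof of the upper bounds.} Let $k:=s(M)\in\{1,2\}$, so that $N=1$ in Proposition \ref{pro_branches}. Set
$$\omega(\rho):=\osc_{M^\rho}u+\rho\|f\|_\infty .$$
This is a nondecreasing function of $\rho$, which is finite for $\rho$ small by (\ref{eq_moser}). Fix $R$ small, put $\omega:=\omega(2R)$, and let $\lambda_0$ be a value taken by $u$ on $M^{2R}$. Lemma \ref{lem_mono}, applied with $\psi=\lambda_0$, gives
$$\int_0^RE_u(t/2)\frac{dt}t\lesssim\omega^2 .$$
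Given $K>1$, let $J:=[R/K,R]$ if $k=1$, and $J:=[R^K,R]$ if $k=2$. In both cases $\int_J\frac{dt}{t|\log t|^{k-1}}=\log K$, so there is $t\in J$ such that
$$|\log t|^{k-1}E_u(t/2)\lesssim\frac{\omega^2}{\log K}.$$
Apply Proposition \ref{pro_branches} to $(u-\lambda_0)/\omega$, with $\rho=t/4$. Given $\eta>0$, if $K$ is large and $R$ is small (independently of $u$), we find $\lambda\in\R$ such that $\|u-\lambda\|_{t/4}\le\eta\,\omega$. By (\ref{eq_moser}), we get $\osc_{M^{t/8}}u\lesssim(\eta+R)\omega$. For a suitable $\eta$ we thus have $\omega(t/8)\le\omega/2$. Hence, for a fixed $K$ and all small $R$,
$$\omega\Big(\frac R{8K}\Big)\le\frac{\omega(2R)}2\ \mbox{ if }k=1,\qquad\omega\Big(\frac{R^K}8\Big)\le\frac{\omega(2R)}2\ \mbox{ if }k=2 .$$
Iterating these inequalities yields the desired bounds.

\medskip
\noindent{\bf Proof of $(iii)$.} Let $Y$ be a separating set of codimension at least $3$, let $U$ be a component of $M\setminus Y$ of positive density, and let $\psi:=\psi_U$. Take a solution $u$ on $M^R$ satisfying (\ref{eq_dirichlet}), so that $\|u-\psi\|^2_R\lesssim R^a$. By (\ref{eq_moser}), $|u|\lesssim1$ on $M^{R/2}$.

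Since $E_\psi(t)\lesssim t^a$, Lemma \ref{lem_mono} (with $R/4$ in place of $R$) and (\ref{eq_cutoff}) show that $\|u-\one_U\|_\rho^2\lesssim R^a$ for all $\rho<R/4$, with a constant independent of $R$. Both $U$ and its complement have positive density. If $R$ is small, $u$ therefore cannot have a limit at the origin.

\medskip
\noindent{\bf Proof of the lower bound in $(ii)$.} Apply Proposition \ref{pro_branches} with $k=1$. We have $N\ge2$. Indeed, a separating set of codimension $2$ provides, by Lemma \ref{lem_cutoff}, a function whose energy tends to zero and which is not close to any constant.

For $\lambda\in\R^N$, let
$$[\lambda]:=\max_i\lambda_i-\min_i\lambda_i,\qquad\psi_\lambda:=\lambda_1+\sum_{i\ge2}(\lambda_i-\lambda_1)\psi_{U_i}.$$
Let $\eta>0$ be a small constant, to be fixed below, and put $\tau:=\eta^2$. Given a solution $u$ on $M^R$ with $f=0$, we call the pair $(R,\lambda)$ \emph{good} if $[\lambda]>0$ and $\|u-\psi_\lambda\|_R\le\eta[\lambda]$. We claim that if $(R,\lambda)$ is good and $R$ is small (independently of $u$), then there is a good pair $(R',\lambda')$ such that
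\begin{equation}\label{eq_step}
R'\le R^{1+\tau},\qquad[\lambda']\ge[\lambda]/2 .
\end{equation}

We may assume that $\lambda_1=0$ and $[\lambda]=1$. By (\ref{eq_moser}), $|u|\lesssim1$ on $M^{R/2}$. Apply Lemma \ref{lem_mono} with $R/4$ in place of $R$, and use that $E_{\psi_\lambda}(t)\lesssim1/|\log t|$. For $R^{1+2\tau}/4\le\rho<R/4$, we obtain
\begin{equation}\label{eq_window}
\|u-\psi_\lambda\|_\rho^2+c\int_\rho^{R/4}E_u(t/2)\frac{dt}t\lesssim\eta^2+\log(1+2\tau)+R^a\lesssim\eta^2
\end{equation}
if $R$ is small, with a constant independent of $\eta$. There is thus $t\in[R^{1+2\tau},R^{1+\tau}]$ such that $E_u(t/2)\lesssim1/|\log R|$. Let $R':=t/4$. By Proposition \ref{pro_branches} and (\ref{eq_cutoff}), there is $\lambda'$ such that $\|u-\psi_{\lambda'}\|_{R'}$ tends to zero with $R$.

Comparing with (\ref{eq_window}), and using that each $U_i$ has positive density, we see that $|\lambda-\lambda'|\lesssim\eta$ for $R$ small. We fix $\eta$ so small that this implies $[\lambda']\ge1/2$. The pair $(R',\lambda')$ is then good if $R$ is small, which proves the claim.

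Take now $\lambda^0$ with $[\lambda^0]=1$ and a small radius $R_0$, and let $u$ be the solution provided by (\ref{eq_dirichlet}) for $\psi_{\lambda^0}$ on $M^{R_0}$. By (\ref{eq_cutoff}), the pair $(R_0,\lambda^0)$ is good. From (\ref{eq_step}) we get good pairs $(R_i,\lambda^i)$ such that
$$|\log R_i|\ge(1+\tau)^i|\log R_0|,\qquad[\lambda^i]\ge2^{-i}.$$
If $\eta$ was taken small enough, the goodness of $(R_i,\lambda^i)$ implies that $\osc_{M^{R_i}}u\ge[\lambda^i]/2$. For $R_{i+1}<\rho\le R_i$, we conclude that
$$\osc_{M^\rho}u\ge2^{-i-2}\gtrsim|\log\rho|^{-\beta},\qquad\beta:=\frac{\log2}{\log(1+\tau)}.\qedhere$$
\end{proof}

\begin{exa}
For $m\ge3$, let $M\subset\R^m$ be the union of the two open half-balls $\{|x|<1,\ \pm x_m>0\}$ and of the window
$$Y:=\{|x|<1,\ x_m=0,\ x_1>0,\ x_2^2+\dots+x_{m-1}^2<x_1^4\}.$$
This domain has the Sobolev property and its germ at $0$ is connected. The set $Y$ is separating, and its tangent cone is a half-line. Neumann harmonic functions are thus only logarithmically continuous at $0$ if $m=3$, and can be discontinuous if $m\ge4$. Connectedness, which is the right condition for the traces of \cite{VV}, is therefore not sufficient here.
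\end{exa}

\section{Complex analytic sets}\label{sect_complex}

Let $X$ be a complex analytic set of pure dimension $d\ge1$ near $0\in\C^n$. Let $\Sigma$ be a nowhere dense analytic subset of $X$ containing $0$ and the singular locus, and let $M$ be the intersection of $X\setminus\Sigma$ with a small ball. Here $m=2d$. We refer to \cite{Ch} for the basic facts about analytic sets.

By (S1), the $\delta$-neighborhood of $\Sigma$ in $M$ has volume $O(\delta^2)$. Logarithmic cut-offs thus give Lipschitz functions $\chi_i$ that vanish near $\Sigma$ and satisfy $0\le\chi_i\le1$, $\chi_i\to1$, and $\|\nabla\chi_i\|_{L^2(M)}\to0$ (as in \cite{LT}). This has two consequences.
\begin{enumerate}[(1)]
\item As $M$ is a minimal submanifold, (\ref{eq_sob}) holds for compactly supported functions \cite{MS}. Truncating and multiplying by $\chi_i$, we see that $M$ has the Sobolev property.
\item Let $u$ be a bounded function on $M$ with bounded Laplacian, for the metric induced by a Hermitian metric of the ambient space. Testing the equation with $u\chi_i^2\zeta^2$, where $\zeta$ is a cut-off function, shows that $u$ has finite energy near $0$. Approximating the test functions as in (1), we see that $u$ is a solution in the sense of (\ref{eq_weak}).
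\end{enumerate}

\begin{pro}\label{pro_lefschetz}
If the germ of $X$ at $0$ is irreducible, then $s(M)\le2$.
\end{pro}

\begin{proof}
The germ of $M$ is connected, which settles the case $d=1$. Assume $d\ge2$.

Take a linear mapping $\pi:\C^n\to\C^d$ whose kernel meets $C(X)$ only at $0$. Near the origin, $\pi_{|X}$ is a finite branched covering and $|x|\lesssim|\pi(x)|$ on $X$. It is unbranched outside a hypersurface $\Delta$, which we choose to contain $\pi(\Sigma)$. Take coordinates $(w,z)\in\C^{d-1}\times\C$ such that the $z$-axis is not contained in $C(\Delta)$. Then $|z|\le C_0|w|$ on $\Delta$, and the projection $\Delta\to\C^{d-1}$ is unbranched outside a hypersurface $\Delta'$. Let
$$D_w:=\{w\}\times\{|z|\le2C_0|w|\},\qquad\Gamma_w:=X\cap\pi^{-1}(D_w\setminus\Delta).$$

We first check, by the classical argument of Zariski and van Kampen, that $\Gamma_w$ is connected for $w\notin\Delta'$ small. Take a small polydisc $P\times D$ and $z_0\in D$ such that $P\times\{z_0\}$ does not meet $\Delta$. The covering is trivial over $P\times\{z_0\}$, which allows us to number its sheets. For $w\in P\setminus\Delta'$, the connected components of the part of $X$ over $(\{w\}\times D)\setminus\Delta$ induce a partition of these sheets. This partition is locally constant with respect to $w$, and hence constant. Each of its classes defines an open and closed subset of the part of $X$ over $((P\setminus\Delta')\times D)\setminus\Delta$, which is connected since $X$ is irreducible. There is thus only one class. As $(\{w\}\times D)\setminus\Delta$ retracts by deformation onto $D_w\setminus\Delta$, the set $\Gamma_w$ is connected.

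Let now $Y\subset M$ satisfy $\codim Y\ge3$. The set $K:=\pi(C(Y))\cup\{0\}$ is a closed subanalytic cone of real dimension at most $2d-3$. We can therefore choose $w_0\in\C^{d-1}$ outside both $C(\Delta')$ and the projection of $K$. The compact set $D_{w_0}$ does not meet $K$. For $t>0$ small, the connected set $\Gamma_{tw_0}$ consequently does not meet $Y$.

Let $U$ be a component of $M\setminus Y$ of positive density. Then $C(U)$ has real dimension $2d$. So has $\pi(C(U))$, since $\pi$ is finite on $C(X)$. By curve selection, there are $p\notin K\cup C(\Delta)$ and an arc $x(t)\in U$ such that $\pi(x(t))/t\to p$. The set $K\cup C(\Delta)$ has real codimension at least $2$, so that $p$ can be joined to $(w_0,2C_0|w_0|)\in D_{w_0}$ by a path in its complement.

Multiply this path by $t$, and modify it slightly so that it starts at $\pi(x(t))$. For $t$ small, the resulting path avoids $\Delta$ and $\pi(Y)$. It hence lifts to a path in $M\setminus Y$ from $x(t)$ to $\Gamma_{tw_0}$, which stays in a ball of radius $O(t)$. We conclude that $\Gamma_{tw_0}\subset U$ for all small $t$. There is thus only one such component $U$, and $Y$ is not a separating set.
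\end{proof}

\begin{thm}\label{thm_complex}
Let $X$ be an analytic subset of pure dimension of a Hermitian manifold, let $x_0\in X$, and let $X'$ be an irreducible component of the germ of $X$ at $x_0$. There is $\alpha>0$ such that every bounded function $u$ on $X_{reg}$ with bounded Laplacian has a limit $u_{X'}(x_0)$ at $x_0$ along $X'$, and
$$|u(x)-u_{X'}(x_0)|\lesssim|\log|x-x_0||^{-\alpha}$$
for $x\in X'\cap X_{reg}$ close to $x_0$. In particular, all the bounded harmonic functions on $X_{reg}$ near $x_0$ have a limit at $x_0$ if and only if $X$ is irreducible at $x_0$. In this case, they are all H\"older continuous at $x_0$ if and only if $X_{reg}$ has no separating set of codimension $2$ at $x_0$.
\end{thm}

\begin{proof}
We may assume that $x_0$ is a singular point. Choose holomorphic coordinates centered at $x_0$ in which the metric is Euclidean at $x_0$, and let $M$ be the intersection of $X'\cap X_{reg}$ with a small ball. By the two observations above and Proposition \ref{pro_lefschetz}, either $(i)$ or $(ii)$ of Theorem \ref{thm_main} applies. This gives the estimate as well as the last assertion. If $X$ is reducible at $x_0$, the characteristic function of $X'$ is harmonic on $X_{reg}$ near $x_0$ and has no limit at this point.
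\end{proof}

\begin{cor}\label{cor_heat}
Let $X$ be a locally irreducible (for instance normal) projective variety, endowed with the Fubini--Study metric. The eigenfunctions of the Laplacian of $X_{reg}$ extend continuously to $X$, and the heat kernel extends continuously to $(0,\infty)\times X\times X$.
\end{cor}

\begin{proof}
By \cite{LT}, the heat kernel is bounded for each $t>0$. Let $(\varphi_j)$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_j$. We then have $\sum_je^{-t\lambda_j}<\infty$ and $\|\varphi_j\|_\infty\le C_te^{t\lambda_j}$ for all $t>0$. By Theorem \ref{thm_complex}, each $\varphi_j$ has a limit at every point of $X$, and so extends continuously. The series $\sum_je^{-t\lambda_j}\varphi_j(x)\varphi_j(y)$ converges uniformly for $t\ge t_0>0$.
\end{proof}

\begin{exa}\label{exa_A2}
Let $X:=\{xy=z^q\}\subset\C^3$, with $q\ge3$, which is a normal surface with an isolated singularity. On $Y:=\{|x|=|y|\}\cap X_{reg}$ we have $|x|=|y|=|z|^{q/2}$, so that $C(Y)$ is contained in the $z$-axis. The sets $\{|x|>|y|\}$ and $\{|x|<|y|\}$ both have positive density in $X$, since the first one contains the graph of $z^q/x$ over a neighborhood of $0$ in $\{|z|<|x|\}$. Hence $Y$ is a separating set (compare \cite{BFN}), and $s(X_{reg})=2$.

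By Theorem \ref{thm_main}, there is a continuous harmonic function near $0\in X$ whose oscillation on $X\cap\bou(0,\rho)$ is at least $c|\log\rho|^{-\beta}$. A scale invariant Harnack inequality would make it H\"older continuous. The inequality of Bombieri and Giusti \cite{BG} therefore has no analogue for area minimizing varieties of real codimension two, even when they are locally irreducible.
\end{exa}

\begin{rem}
The Sobolev property is automatic in the complex case, but it is a restriction for real manifolds, as it excludes outward cusps. We also do not treat arbitrary bounded measurable coefficients, and we make no claim of uniformity of the exponents and constants with respect to the point $x_0$.
\end{rem}

\end{document}
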